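# Optimal AND testing via the diamond swap, and polynomial bounds for approximate polymorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** If a Boolean function violates $f(x\wedge y)=f(x)\wedge f(y)$ with probability $\delta$, then it is $O(\sqrt\delta)$-close to a constant or an AND. This is optimal, and it settles the quantitative AND testing problem of Filmus, Lifshitz, Minzer and Mossel. The proof uses the coordinate swap behind the Diamond test for direct sums. We also prove polynomial bounds for approximate polymorphisms of every Boolean function and of every monotone predicate. Finally, we improve the Friedgut–Regev removal lemma for Kneser graphs from tower type to polynomial.

## 1. Introduction

Functions $f_1,\dots,f_m:\{0,1\}^n\to\{0,1\}$ form a *generalized polymorphism* of $P\subseteq\{0,1\}^m$ if $(f_1(x^1),\dots,f_m(x^m))\in P$ whenever every column $(x^1_i,\dots,x^m_i)$ lies in $P$. Suppose this fails with probability $\delta$ when the columns are sampled independently. How small must $\delta$ be to guarantee that the functions are $\varepsilon$-close to an exact solution?

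### Previous results

Polynomial dependence is known for linearity testing [BLR] and for Arrow's theorem [Kel]. The best bounds in the other main cases were as follows.

* **AND.** The test was proposed by Parnas, Ron and Samorodnitsky [PRS], and it also describes the doctrinal paradox in judgement aggregation. Nehama [Neh] proved $\varepsilon=O((n\delta)^{1/3})$. Filmus, Lifshitz, Minzer and Mossel [FLMM] removed the dependence on $n$, with bounds that are quasi-polynomial at best. They asked for the optimal dependence and suggested that it is polynomial.
* **Arbitrary functions.** Chase, Filmus, Minzer, Mossel and Saurabh [CFMMS] replaced AND by any Boolean function $g$. Their bound is of tower type. They remark that it can be made doubly exponential, and polynomial for many specific $g$. The dependence in general is their Open Question 2.
* **Monotone predicates and Kneser graphs.** Friedgut and Regev [FR] proved that a family of $pn$-sets spanning a $\delta$ fraction of the disjoint pairs is $\varepsilon$-close to intersecting, with $1/\delta=\mathrm{Tower}(O(\log(1/\varepsilon)))$. Better bounds are known for families of nearly extremal size [DT]. Lifshitz [Lif] extended the removal lemma to matchings by a regularity method. Alekseev and Filmus [AF] treated all Boolean predicates, with tower-type bounds even for monotone ones.

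### New results

Write $\mathrm{AND}_T(x)=\prod_{i\in T}x_i$, so that $\mathrm{AND}_\emptyset=1$. Operations on strings are coordinatewise, and $\mu_p$ is the $p$-biased measure on $\{0,1\}^n$. No constant below depends on $n$.

**Theorem 1 (optimal AND testing).** There is an absolute constant $C$ with the following property. Let $m\ge2$, let $x^1,\dots,x^m$ be independent samples from any full-support product measure $\mu$ on $\{0,1\}^n$, and put $z=x^1\wedge\dots\wedge x^m$. For Boolean functions $f_0,\dots,f_m$, let $\alpha_j=\mathbb E_\mu f_j$ and
$$\delta=\Pr[f_0(z)\ne f_1(x^1)\wedge\dots\wedge f_m(x^m)].$$
Then some $F$, either $0$ or an $\mathrm{AND}_T$, satisfies
$$\Pr_\mu[f_j\neq F]\prod_{k\in[m]\setminus\{j\}}\alpha_k\le C\delta\quad(j\in[m]),\qquad \Pr[f_0(z)\ne F(z)]=O_m(\delta).$$
In particular, if all the functions equal $f$, then $f$ is $(C\delta)^{1/m}$-close to $0$ or to an AND. The exponent $1/m$ is optimal.

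**Theorem 2 (all functions).** For every $m$ there are $C,c>0$ with the following property. Let $g:\{0,1\}^m\to\{0,1\}$, let $x^1,\dots,x^m$ be independent and uniform, and put $z=g(x^1,\dots,x^m)$. Suppose that
$$\Pr[f_0(z)\ne g(f_1(x^1),\dots,f_m(x^m))]\le\delta .$$
Then there are Boolean functions $F_0,\dots,F_m$ with $F_0(z)=g(F_1(x^1),\dots,F_m(x^m))$ identically, such that $\Pr[f_0(z)\neq F_0(z)]$ and all $\Pr[f_j(x^j)\ne F_j(x^j)]$ are at most $C\delta^c$.

**Theorem 3 (monotone predicates).** Let $P\subseteq\{0,1\}^m$ be nonempty and downward closed, and let $\nu$ be a full-support distribution on $P$ with coordinate means $p_j$. There are $C,c>0$ with the following property. If $(f_1,\dots,f_m)$ violates $P$ with probability $\delta$ under $\nu^n$, then there is a generalized polymorphism $(F_1,\dots,F_m)$ of $P$ with $F_j\le f_j$ and $\mu_{p_j}(F_j\ne f_j)\le C\delta^c$.

**Theorem 4 (polynomial Kneser removal).** For $m\ge2$ and $\gamma>0$ there are $C,c>0$ with the following property. Let $\gamma n\le k\le(1/m-\gamma)n$ and $\mathcal F_1,\dots,\mathcal F_m\subseteq\binom{[n]}k$. Suppose that a $\delta$ fraction of the $m$-tuples of pairwise disjoint $k$-sets lie in $\prod_j\mathcal F_j$. Then all these tuples can be destroyed by deleting at most $C\delta^c\binom nk$ sets.

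For $m=2$, this says that a family spanning a $\delta$ fraction of the edges of the Kneser graph is $C\delta^c$-close to intersecting. A polynomial loss is necessary. For $k=pn$, the sets avoiding $[t]$ have density about $(1-p)^t$ and $\delta\approx(1-2p)^t$, and by Erdős–Ko–Rado at least half of them must be deleted.

### The idea

For a mask $s\in\{0,1\}^n$, let $\phi_s(a,b)$ have $i$th coordinate $a_i$ if $s_i=0$ and $b_i$ otherwise. The Diamond test, proposed by Dinur and Golubev [DG] and proved sound by Westover, Yu and Zheng [WYZ], checks that
$$f(a)+f(b)=f(\phi_s(a,b))+f(\phi_s(b,a)).$$
Its principle is that approximate invariance under swapping coordinates forces a function to split across coordinates. Our starting point is that
$$a\wedge b=\phi_s(a,b)\wedge\phi_s(b,a).$$
So the AND test contains a multiplicative Diamond test, which leads to Theorem 1. Theorem 2 uses the same hybrids, with a mask determined by the other inputs.

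As in [WYZ] and [DDGKS], we allow a different function at each query throughout. Theorems 3 and 4 use this device but not the swap. Their main tool is a new entropy inequality, Proposition 7.

We do not settle the dependence for all Boolean predicates, or for the other product graphs treated in [FR].

Logarithms are natural, and $D(\cdot\|\cdot)$ is relative entropy.

## 2. AND testing

Write $\mu_A$ for $\mu$ conditioned on $A$. Total variation distance satisfies
$$\mathrm{TV}(\mu_A,\mu_B)=1-\frac{\mu(A\cap B)}{\max(\mu(A),\mu(B))}.\tag{1}$$

We use Soleimanifar and Wright's bound [SW] for the product test, which was first analyzed by Harrow and Montanaro [HM]. In our notation it reads as follows. Let $\mu=\bigotimes_i\mu_i$ be a product measure on a finite product set, and let $\psi$ be a real unit vector in $L^2(\mu)$. Let $\omega$ be the maximum of $|\langle\psi,u\rangle|^2$ over unit vectors of the form $u(x)=\prod_iu_i(x_i)$. Then
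$$\mathbb E_{a,b\sim\mu,\ s}\ \psi(a)\psi(b)\psi(\phi_s(a,b))\psi(\phi_s(b,a))\le\frac{\omega^2+2}{3},\tag{2}$$
where $s$ is uniform. The left side is the acceptance probability $\langle\psi^{\otimes2},\prod_i\frac{I+\mathrm{SWAP}_i}2\,\psi^{\otimes2}\rangle$ of the product test. The same form defines the swap norm of [BKLM].

**Proposition 5 (multiplicative Diamond test).** Let $\mu$ be a full-support product measure on a finite product set, and let $A$ be nonempty. Suppose that for independent $a,b\sim\mu_A$ and uniform $s$, both $\phi_s(a,b)$ and $\phi_s(b,a)$ lie in $A$ with probability at least $1-\eta$. Then some product set $Q=\prod_iQ_i$ has $\mathrm{TV}(\mu_A,\mu_Q)=O(\eta)$, with an absolute constant.

*Proof.* We may assume that $\eta$ is small. Put $\alpha=\mu(A)$ and $\psi=1_A/\sqrt\alpha$. The left side of (2) is at least $1-\eta$, so $\sqrt\omega\ge\omega^2\ge1-3\eta$. Taking absolute values, we obtain nonnegative unit vectors $u_i$ whose product $u$ satisfies $\|u-\psi\|^2\le6\eta$. It remains to round $u$ to a multiple of an indicator.

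Consider the product probability measure $\lambda=u^2\mu$, and put $\xi=\log(\sqrt\alpha\,u)$ on its support. We have $\mathbb E_\lambda(1-\psi/u)^2\le6\eta$. The ratio $\psi/u$ equals $e^{-\xi}$ on $A$ and $0$ off $A$. Since $|1-e^{-\xi}|\ge\frac12\min(1,|\xi|)$, it follows that
$$\mathbb E_\lambda\min(1,\xi^2)\le24\eta.$$

Let $x,x'\sim\lambda$ be independent, and put $\zeta_i=\log(u_i(x_i)/u_i(x_i'))$. For $0\le t\le1$,
$$\prod_i\mathbb E\cos(t\zeta_i)=|\mathbb E_\lambda e^{\mathrm it\xi}|^2\ge(1-48\eta)^2 .$$
Each factor is the squared modulus of a characteristic function, so it lies in $[0,1]$. Taking logarithms gives $\sum_i\mathbb E(1-\cos t\zeta_i)=O(\eta)$. Now integrate over $t$, using $1-\frac{\sin y}{y}\ge\frac17\min(1,y^2)$. The numbers $\eta_i=\mathbb E\min(1,\zeta_i^2)$ then satisfy $\sum_i\eta_i=O(\eta)$.

For each $i$, fix a value of $x_i'$ given which $\min(1,\zeta_i^2)$ has mean at most $\eta_i$. Put $\kappa_i=u_i(x_i')$ and $Q_i=\{y:\kappa_i/e\le u_i(y)\le e\kappa_i\}$. Then
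$$\|u_i-\kappa_i1_{Q_i}\|^2=\mathbb E_{\lambda}\big(1-\kappa_i1_{Q_i}(x_i)/u_i(x_i)\big)^2\le(e-1)^2\eta_i\le3\eta_i.$$
So $v_i=1_{Q_i}/\sqrt{\mu_i(Q_i)}$ satisfies $\langle u_i,v_i\rangle\ge\langle u_i,v_i\rangle^2\ge1-3\eta_i$. Hence $v=\prod_i v_i$ has $\langle u,v\rangle\ge1-O(\eta)$, and so $\|\psi-v\|^2=O(\eta)$. Finally,
$$\frac{\mu(A\cap Q)}{\max(\mu(A),\mu(Q))}\ge\frac{\mu(A\cap Q)^2}{\mu(A)\mu(Q)}=\langle\psi,v\rangle^2\ge1-O(\eta).\qquad\blacksquare$$

**Proof of Theorem 1.** Let $c_0$ be a small absolute constant. If $\delta\ge c_0\prod_{j=1}^m\alpha_j$, then $F=0$ works. Otherwise put $\eta=\delta/\prod_{j=1}^m\alpha_j<c_0$, $A_j=f_j^{-1}(1)$ and $\mathcal A=A_1\times\dots\times A_m$.

Suppose that $W,W'$ are coupled $m$-tuples, each with law $\mu^m$, which always have the same AND. We claim:

> Given $W\in\mathcal A$, the law of $W'$ is within $\eta$ of $\bigotimes_j\mu_{A_j}$ in total variation.

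Indeed, if $W\in\mathcal A$ and $W'\notin\mathcal A$, then either the test fails at $W$ with $f_0=0$, or it fails at $W'$ with $f_0=1$. These two probabilities sum to $\delta$. So the conditional law has mass at most $\eta$ outside $\mathcal A$. On $\mathcal A$ it is pointwise at most $\bigotimes_j\mu_{A_j}$. This proves the claim.

We apply the claim to three couplings.

1. *Exchange $x^1$ and $x^j$.* This gives $\mathrm{TV}(\mu_{A_1},\mu_{A_j})\le\eta$.

2. *Replace $(x^1,x^2)$ by $(\phi_s(x^1,x^2),\phi_s(x^2,x^1))$.* For $a\sim\mu_{A_1}$ and $b\sim\mu_{A_2}$ we get $\Pr[\phi_s(a,b)\notin A_1]\le\eta$. By item 1, this probability is at most $2\eta$ when $b\sim\mu_{A_1}$. So Proposition 5 applies to $A_1$ with parameter $4\eta$. It gives a subcube $Q=\{x:x_T=\mathbf 1,\ x_U=\mathbf 0\}$ with $\mathrm{TV}(\mu_{A_j},\mu_Q)=O(\eta)$ for all $j$.

3. *Resample $x^1_i$ from $\mu_i$ wherever $x^2_i=0$.* Given $W\in\mathcal A$, both $x^2$ and the new $x^1$ lie in $Q$ with probability $1-O(\eta)$. But when $x^2\in Q$, every coordinate in $U$ is resampled. Therefore $\mu(x_U=\mathbf 0)\ge1-O(\eta)$.

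Let $B=\{x:x_T=\mathbf 1\}$. Items 2 and 3 give $\mathrm{TV}(\mu_{A_j},\mu_B)=O(\eta)$. By (1), $\mu(A_j\triangle B)=O(\eta\alpha_j)$, which is the first assertion for $F=\mathrm{AND}_T$. It also gives $\mu^m(\mathcal A\triangle B^m)=O_m(\delta)$, and hence the assertion about $f_0$.

If all the functions equal $f$, with mean $\alpha$, then the distance $\varepsilon$ from $f$ to the class satisfies both $\varepsilon\le\alpha$ and $\varepsilon\alpha^{m-1}\le C\delta$. Thus $\varepsilon^m\le C\delta$.

For optimality, take $\mu$ uniform, fix $k\ge1$, and let $f(x)=1$ exactly when $x_1=\dots=x_k=0$ and $|x|\ge0.4n$. As $n\to\infty$, we have $\alpha\to2^{-k}$ and $\Pr[f(z)=1]\to0$, so $\delta\to2^{-km}$. The function $f$ equals $1$ on at most half the support of any AND. So its distance from every AND, and from $0$, is at least $\alpha$. ∎

## 3. Arbitrary functions: proof of Theorem 2

Implicit constants here depend only on $m$. We may assume that $\delta$ is positive and sufficiently small. After discarding irrelevant variables, we may assume that $g$ depends on all its variables. Constant $g$ is trivial, and for $m=1$ we keep $f_1$ and let it determine $F_0$. So let $m\ge2$. Call an index $j$ *linear* if flipping the $j$th input always flips $g$.

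**Step 1: round the nearly constant functions.** Put $K=m^34^m+2m+1$. Consider the $m+1$ intervals $(\delta^{K^{-\ell}},\delta^{K^{-\ell-1}}]$, for $0\le\ell\le m$. One of them contains none of the numbers $\min(\mathbb Ef_j,1-\mathbb Ef_j)$, $j\in[m]$. Write it as $(\varepsilon^K,\varepsilon]$. It suffices to find an exact solution within distance $O(\varepsilon)$.

Replace each $f_j$, $j\in[m]$, that is $\varepsilon^K$-close to a constant by that constant. Let $h$ be the resulting restriction of $g$, and let $J$ be the set of variables on which $h$ depends. Then
$$\Pr\big[f_0(z)\ne h\big((f_j(x^j))_{j\in J}\big)\big]\le\eta:=(m+1)\varepsilon^K.\tag{3}$$
Every pattern of values of the functions indexed by $J$ has probability at least $\varepsilon^m$. The functions indexed by $[m]\setminus J$ will not be changed again. If $J=\emptyset$, take $F_0$ to be the constant $h$. So assume $J\ne\emptyset$.

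**Step 2: nonlinear indices give small juntas.** Let $j\in J$ be nonlinear, and put $y=(x^k)_{k\ne j}$. Let $R=R(y)$ be the set of $i$ for which $z_i$ does not depend on $x^j_i$, given $y$. The events $i\in R$ are independent, with a common probability $\theta\ge2^{1-m}$. Let $E$ be the event, determined by $y$, that $h$ is sensitive to its $j$th input in (3). Then $\Pr[E]\ge\varepsilon^m$.

Put $T_j=\{i:\Pr[i\in R\mid E]<\theta/2\}$. Conditioning on $E$ costs relative entropy at most $m\log(1/\varepsilon)$. Relative entropy with respect to a product measure is superadditive, and by Pinsker's inequality each $i\in T_j$ contributes at least $\theta^2/2$. Therefore
$$|T_j|\le m4^m\log(1/\varepsilon).$$

Replace $x^j$ by the hybrid $\phi_{1_R}(x^j,x')$, where $x'$ is fresh and uniform. This preserves both the distribution of the inputs and the value of $z$. Given $E$, it therefore changes $f_j$ with probability at most $2\eta/\varepsilon^m$.

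Write $\hat f_j$ for the Fourier transform of $(-1)^{f_j}$. For fixed $R$, the probability of a change is $\frac12\sum_{S\cap R\neq\emptyset}\hat f_j(S)^2$. Averaging over $R$ given $E$, we get
$$\frac\theta4\sum_{S\not\subseteq T_j}\hat f_j(S)^2\le\frac{2\eta}{\varepsilon^m}.$$
Rounding the conditional expectation of $f_j$ on the coordinates $T_j$ shows that $f_j$ is $O(\eta/\varepsilon^m)$-close to a Boolean function $F_j$ of those coordinates. Let $T$ be the union of the sets $T_j$.

**Step 3: linear indices give parities.** Let $j\in[m]$ be linear. Then $z=x^j\oplus w(y)$, where the bits of $w(y)$ are independent with mean in $[2^{1-m},1-2^{1-m}]$.

We claim that $j\in J$ and that $h$ is always sensitive to $j$. Otherwise, for a set of $y$ of measure at least $\varepsilon^m$, the value of $h$ in (3) does not depend on $x^j$. Fixing the best such $y$ shows that $f_0$ is $\eta/\varepsilon^m$-close to a constant. Since $z$ is uniform, the value of $h$ in (3) is then constant except with probability $\eta+\eta/\varepsilon^m<\varepsilon^m$. This contradicts $J\neq\emptyset$.

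So the value of $h$ in (3) has the form $f_j(x^j)\oplus H(y)$. Let $\chi_S$ denote the Fourier characters, and put $c_S=\mathbb E_y(-1)^{H(y)}\chi_S(w(y))$. Then
$$1-2\eta\le\sum_S\hat f_0(S)\hat f_j(S)c_S.$$
For $S\ne S'$ we have
$$|c_S|+|c_{S'}|\le\max_\pm\mathbb E|\chi_S(w)\pm\chi_{S'}(w)|=1+|\mathbb E\chi_{S\triangle S'}(w)|\le2-2^{2-m}.$$
Thus there is a set $S_0$ such that $|c_S|\le1-2^{1-m}$ for all $S\neq S_0$. By AM–GM and Parseval,
$$\sum_{S\ne S_0}\big(\hat f_0(S)^2+\hat f_j(S)^2\big)\le2^{m+1}\eta .$$
Hence each of $f_0,f_j$ is $O(\eta)$-close to the parity on $S_0$ or its negation. Let $F_j$ be this approximation to $f_j$. The set $S_0$ is determined by $f_0$, so it is the same for every linear $j$.

**Step 4: obtain an exact solution.** Replacing $f_j$ by $F_j$ for all $j\in J$ makes the error in (3) at most $\eta'=O(\varepsilon^{K-m})$.

If every index is linear, replace $f_0$ by its approximation too. The two sides then differ by a constant, which must be zero, and we are done.

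If there are both a linear index and a nonlinear index $k$, then $S_0\subseteq T$. Indeed, for $i\in S_0\setminus T$, flipping $x^k_i$ never changes $h((F_j(x^j))_j)$, yet it changes $\chi_{S_0}(z)$ with probability at least $2^{1-m}$. This is impossible when the error is $O(\eta')$.

So in all remaining cases, every $F_j$ with $j\in J$ depends only on $T$. Since $|T|\le m^24^m\log(1/\varepsilon)$, our choice of $K$ gives $\eta'<2^{-m|T|}$. Fix all input coordinates outside $T$ so that the conditional error is at most $\eta'$. Only $2^{m|T|}$ inputs remain, so the conditional error is zero.

Let $F_0$ be the resulting restriction of $f_0$, viewed as a function on $\{0,1\}^n$ that depends only on $T$. Then $F_0(z)=h((F_j(x^j))_{j\in J})$ identically, and consequently $\Pr[f_0(z)\ne F_0(z)]\le\eta'$. ∎

## 4. An entropy inequality

Throughout this section, $P=\{w\in\{0,1\}^m:|w|\le d\}$ with $1\le d\le m$. The distribution $\nu$ on $P$ has all masses at least $\zeta>0$, and its mean is $p$. Constants depend only on $m$ and $\zeta$.

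For $\lambda\in\mathbb R^m$, let $q_\lambda(w)\propto\nu(w)e^{\langle\lambda,w\rangle}$, and let $\bar q$ be the mean of $q_\lambda$. Given $0<a<1$, put
$$v_j=\frac{1-e^{-a\lambda_j}}a,\qquad G(\lambda)=\langle v,\bar q-p\rangle,\qquad B(\lambda)=\sum_j\bar q_j\,(v_j+e^{-\lambda_j}-1).$$
Each summand of $B$ is nonnegative, because $s^a\le1+a(s-1)$ for $s>0$.

**Lemma 6.** There are $a\in(0,1/4]$ and $C_1\ge1$ such that $B(\lambda)+D(q_\lambda\|\nu)\le C_1G(\lambda)$ for all $\lambda$.

*Proof.* We compare both sides with $\min(1,\|\lambda\|_2^2)$.

*The left side.* For fixed $a$, it is $O(\|\lambda\|_2^2)$ when $\|\lambda\|_2\le1$, by Taylor expansion. It is also bounded. Indeed, $D(q_\lambda\|\nu)\le\log(1/\zeta)$ and $v_j\le1/a$, and since $P$ is downward closed,
$$\bar q_je^{-\lambda_j}=\sum_{w:w_j=1}q_\lambda(w-e_j)\frac{\nu(w)}{\nu(w-e_j)}\le\frac1\zeta.$$

*The right side, for large $\lambda$.* Put $R=4/\zeta^2$ and require $a\le1/R$. Let $w^*$ indicate the $d$ largest positive coordinates of $\lambda$, or all the positive coordinates if there are fewer than $d$. For each $w\in P$, the vector $w^*-w$ is a sum of vectors of the forms
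$$e_j\ \ (\lambda_j>0),\qquad -e_k\ \ (\lambda_k\le0),\qquad e_j-e_k\ \ (\lambda_j\ge\lambda_k>0).$$
To see this, note that if $w$ uses a positive coordinate outside $w^*$, then $|w^*|=d\ge|w|$. So all such coordinates can be paired with distinct coordinates of $w^*$ outside $w$.

Each vector $u$ of these forms satisfies $\langle\lambda,u\rangle\ge0$ and $0\le\langle v,u\rangle\le\langle\lambda,u\rangle e^{a\langle\lambda,u\rangle}$. Writing $\Delta_w=\langle\lambda,w^*-w\rangle$, we get
$$0\le\langle v,w^*-w\rangle\le\Delta_we^{a\Delta_w}.\tag{4}$$
We have $q_\lambda(w)\le\nu(w)e^{-\Delta_w}/\zeta$ and $\Delta e^{-3\Delta/4}\le1$. So (4) gives $\langle v,w^*-\bar q\rangle\le1/\zeta$. Since $0,e_1,\dots,e_m\in P$, the lower bound in (4) gives
$$\langle v,w^*-p\rangle\ge\zeta\max_{w\in P}\langle v,w^*-w\rangle\ge\zeta\|v\|_\infty .$$
If $\|\lambda\|_\infty\ge R$, then $\|v\|_\infty\ge R/2$, and hence $G(\lambda)\ge\zeta R/2-1/\zeta\ge1$.

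*The right side, for $\|\lambda\|_\infty\le R$.* For $t\in[0,1]$, all masses of $q_{t\lambda}$ are at least $\zeta e^{-mR}$. So its covariance matrix is at least $c_1I$, for some $c_1>0$ independent of $a$. Integrating in $t$ gives $\langle\lambda,\bar q-p\rangle\ge c_1\|\lambda\|_2^2$. Also $|v_j-\lambda_j|\le2a\lambda_j^2$. Thus $G(\lambda)\ge(c_1-2a)\|\lambda\|_2^2$. Take $a=\min(1/R,c_1/4)$. ∎

View a point of $P^n$ as a tuple of strings $(x^1,\dots,x^m)$. For a distribution $\pi$ on $P^n$, let $\pi_j$ be the law of $x^j$.

**Proposition 7.** There is $K=K(m,\zeta)\ge1$ with the following property. Let $f_j:\{0,1\}^n\to[0,1]$ and $\delta=\mathbb E_{\nu^n}\prod_jf_j(x^j)$. Then every distribution $\pi$ on $P^n$ satisfies
$$\log\frac1\delta\le\frac12D(\pi\|\nu^n)+K\sum_j\Big(D(\pi_j\|\mu_{p_j})+\mathbb E_{\pi_j}\log\frac1{f_j}\Big).$$

The proof is in the spirit of semigroup proofs of hypercontractivity, and uses the one-sided noise of [Lif, FLMM]. We move noise from the measure to the functions while keeping $\delta$ fixed.

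*Proof.* By replacing $f_j$ with $\max(f_j,\tau)$ and letting $\tau\to0$, we may assume that $f_j>0$.

**The interpolation.** Let $N_{j,t}$ be the channel on a bit that always keeps $0$, and keeps $1$ with probability $\theta_j(t)=p_j+(1-p_j)e^{-t}$. The joint channel $\bigotimes_jN_{j,t}$ maps $P$ into $P$, and its matrix is $I+O_m(t)$. Inverting it, we find $t_0=t_0(m,\zeta)\in(0,1]$ such that for $0\le t\le t_0$, the measure $\nu$ is the image of a distribution $\nu_t$ on $P$ with all masses at least $\zeta/2$.

The means of $\nu_t$ are $p_j(t)=p_j/\theta_j(t)$. We chose $\theta_j$ so that
$$\kappa_j:=-\theta_j'/\theta_j=1-p_j(t).$$
Let $f_{j,t}(x)$ be the expectation of $f_j$ after applying $N_{j,t}$ independently to each bit of $x$. Then $\mathbb E_{\nu_t^n}\prod_jf_{j,t}=\delta$ for all $t$.

Define $Lf(x)=\sum_ix_i(f(x^{i\to0})-f(x))$, and let $L_j$ be $L$ acting on the string $x^j$. Differentiating the channel and its inverse gives, for every fixed function $F$ on $P^n$,
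$$\partial_tf_{j,t}=\kappa_jLf_{j,t},\qquad\partial_t\,\mathbb E_{\nu_t^n}F=-\sum_j\kappa_j\mathbb E_{\nu_t^n}L_jF.\tag{5}$$

Take $a$ and $C_1$ from Lemma 6 for the mass bound $\zeta/2$, and put $b=4C_1/t_0$. Define
$$\Psi(t,\sigma)=aD(\sigma\|\nu_t^n)+\sum_j\Big(bD(\sigma_j\|\mu_{p_j(t)})+\mathbb E_{\sigma_j}\log\frac1{f_{j,t}}\Big),\qquad\Phi(t)=\min_\sigma\Psi(t,\sigma),$$
where $\sigma$ ranges over distributions on $P^n$. Every term is nonnegative.

The derivative $\partial_t\Psi$ is bounded uniformly in $\sigma$, so $\Phi$ is Lipschitz. Fix $t\in(0,t_0)$ at which $\Phi$ is differentiable, and a minimizer $\sigma$ at $t$. Since $\Psi(\cdot,\sigma)-\Phi$ has a minimum at $t$, we have $\Phi'(t)=\partial_t\Psi(t,\sigma)$. We will prove that
$$-\Phi'(t)\ge\frac{4a}{t_0}D(\sigma\|\nu_t^n).\tag{6}$$

**The form of the minimizer.** The distribution $\sigma$ has full support. Otherwise, mixing in $\nu_t^n$ with small weight $\tau$ would decrease the first term of $\Psi$ by order $\tau\log(1/\tau)$, while increasing the other terms, which are convex, by $O(\tau)$.

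Put $\rho_j=\sigma_j/\mu_{p_j(t)}$, and define $h_j>0$ by $f_{j,t}=h_j^a\rho_j^b$. The Lagrange multiplier condition says that
$$\sigma(x^1,\dots,x^m)\propto\nu_t^n(x^1,\dots,x^m)\prod_jh_j(x^j).\tag{7}$$
For $x=x^j$, put
$$s_{ji}=\frac{h_j(x^{i\to0})}{h_j(x^{i\to1})},\qquad r_{ji}=\frac{\rho_j(x^{i\to0})}{\rho_j(x^{i\to1})}.$$
Both ratios depend only on the bits of $x^j$ other than the $i$th. By (7), the law of column $i$ given all the other columns is the tilt $q_{\lambda^i}$ of $\nu_t$, where $\lambda^i_j=-\log s_{ji}$.

**The derivative.** Apply (5), taking $F$ to be $\sigma/\nu_t^n$ and $\rho_j$, frozen at the present time. This gives
$$\begin{aligned}-\Phi'(t)&=\sum_j\kappa_j\,\mathbb E_\sigma\Big[\frac{Lf_{j,t}}{f_{j,t}}-a\frac{Lh_j}{h_j}-b\frac{L\rho_j}{\rho_j}\Big]\\&=\sum_{j,i}\kappa_j\,\mathbb E_\sigma\Big[x^j_i\big(s_{ji}^ar_{ji}^b-1-a(s_{ji}-1)-b(r_{ji}-1)\big)\Big].\end{aligned}$$
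Since $r^b\ge1+b(r-1)$, we have
$$s^ar^b-1-a(s-1)-b(r-1)\ \ge\ b(s^a-1)(r-1)-\big(1-s^a+a(s-1)\big).\tag{8}$$

Let $\beta=\sigma(x_i^j=1\mid x^j_{-i})$. Then $r_{ji}=\frac{(1-\beta)p_j(t)}{\beta(1-p_j(t))}$, so
$$\kappa_j\,\mathbb E_\sigma[x^j_i(r_{ji}-1)\mid x^j_{-i}]=p_j(t)-\beta .$$
Because $s_{ji}$ is a function of $x^j_{-i}$, it follows that
$$\kappa_j\,\mathbb E_\sigma[x^j_i(s_{ji}^a-1)(r_{ji}-1)]=\mathbb E_\sigma[(1-s_{ji}^a)(x^j_i-p_j(t))].$$

Use this identity on the first term of (8), and $\kappa_j\le1$ on the second. Then condition on all columns except the $i$th. With $G$ and $B$ defined relative to $\nu_t$, we obtain
$$-\Phi'(t)\ge a\sum_i\mathbb E_\sigma\big[bG(\lambda^i)-B(\lambda^i)\big]\ge\frac{4a}{t_0}\sum_i\mathbb E_\sigma D(q_{\lambda^i}\|\nu_t),$$
where the second inequality is Lemma 6. The last sum is at least $D(\sigma\|\nu_t^n)$, by the chain rule and convexity (Han's inequality for relative entropy). This proves (6).

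**Conclusion.** By (6), $\Phi$ is nonincreasing. Since $\Phi\ge0$, some point of differentiability $t$ has $-\Phi'(t)\le\Phi(0)/t_0$. Its minimizer satisfies $D(\sigma\|\nu_t^n)\le\Phi(0)/(4a)$. By Jensen's inequality,
$$\log\frac1\delta\le D(\sigma\|\nu_t^n)+\sum_j\mathbb E_{\sigma_j}\log\frac1{f_{j,t}}\le\Big(\frac1{4a}+1\Big)\Phi(0)\le\Big(\frac1{4a}+1\Big)\Psi(0,\pi).$$
The coefficient of $D(\pi\|\nu^n)$ on the right is $\frac14+a\le\frac12$. Take $K=b(1+\frac1{4a})$. ∎

## 5. Removal lemmas

We repeatedly delete vertices of large degree, a device also used by Fox and Lovász [FL].

**Lemma 8.** Let $\Gamma$ be a distribution on a finite set $V_1\times\dots\times V_m$, with marginals $\Gamma_j$, and let $c,\delta_0\in(0,1)$. Suppose that for every product set of measure $\delta\in(0,\delta_0]$, the conditioned distribution $\pi$ satisfies
$$\max_jD(\pi_j\|\Gamma_j)\ge2c\log(1/\delta).$$
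Then any product set of measure $\delta$ can be reduced to measure zero by deleting elements of its factors of total marginal measure $O_{c,\delta_0}(\delta^c)$.

*Proof.* We may assume that $0<\delta\le\delta_0$. Choose $j$ as in the hypothesis, and put $\rho=\pi_j/\Gamma_j$, so that $\rho\le1/\delta$. The set $S=\{\rho>\delta^{-c}\}$ has $\Gamma_j(S)\le\delta^c$. Moreover,
$$2c\log(1/\delta)\le\mathbb E_{\pi_j}\log\rho\le(c+\pi_j(S))\log(1/\delta),$$
so $\pi_j(S)\ge c$. Deleting $S$ from the $j$th factor leaves a product set of measure at most $(1-c)\delta$. Repeat. By finiteness the measure eventually reaches zero, and the total cost is at most $\sum_{\ell\ge0}((1-c)^\ell\delta)^c\le\delta^c/c^2$. ∎

**Proof of Theorem 3.** Assume $\delta<1$. A vector lies outside $P$ exactly when its support contains a minimal set $S$ with $1_S\notin P$. We treat each such $S$ separately. Put $A_j=f_j^{-1}(1)$.

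If $S=\{j\}$, then $x^j=\mathbf 0$ always. So $f_j(\mathbf 0)=0$, and there is nothing to do.

If $|S|\ge2$, the projection $\nu_S$ of $\nu$ has support $\{w\in\{0,1\}^S:|w|\le|S|-1\}$, so Section 4 applies to it. Apply Proposition 7 to the indicators of the factors of any product set of measure $\delta'>0$, with $\pi$ the conditioned measure. Since $D(\pi\|\nu_S^n)=\log(1/\delta')$, we get
$$\sum_{j\in S}D(\pi_j\|\mu_{p_j})\ge\frac1{2K}\log\frac1{\delta'}.$$
So Lemma 8 applies to $\nu_S^n$. The set $\prod_{j\in S}A_j$ has measure at most $\delta$, and deletions of total measure $O(\delta^c)$ reduce its measure to zero.

Perform these deletions for every $S$, and let $F_j$ indicate what remains of $A_j$. Since $\nu$ has full support, $(F_1,\dots,F_m)$ is a generalized polymorphism. ∎

For Theorem 4 we need a standard contraction inequality (see, for example, [CGM]). If $R$ is a random $M$-subset of a finite set and $R'$ is a uniform $\ell$-subset of $R$, then
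$$D(R'\|\mathrm{unif})\le\frac\ell M\,D(R\|\mathrm{unif}).\tag{9}$$
Here is a proof. Order $R$ randomly, and let $D_t$ be the divergence of its first $t$ elements from uniform. Since $D_0=0$, it suffices to show that $D_t$ is convex in $t$. Given the first $t-1$ elements, the next two form an exchangeable pair $(y,y')$ of distinct elements from a set of some size $N$. Let $q$ be their common marginal. Comparing with $q\otimes q$ conditioned on distinctness gives the entropy bound
$$H(y,y')\le2H(y)+\log(1-\|q\|_2^2)\le2H(y)+\log(1-1/N).$$
Averaging gives $D_{t+1}-D_{t-1}\ge2(D_t-D_{t-1})$, as required.

**Proof of Theorem 4.** Let $U$ be the uniform distribution on $m$-tuples of pairwise disjoint $k$-sets. We verify the hypothesis of Lemma 8 for $U$. Bounded $n$ is handled by enlarging $C$, so assume that $n$ is large. Let $\delta=U(\prod_j\mathcal F_j)>0$, and let $\sigma$ be $U$ conditioned on $\prod_j\mathcal F_j$.

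Let $K=K(m,\gamma)$, $\tau=\gamma/(8K)$ and $p=k/n+\tau$. Define $\nu(e_j)=p$ and $\nu(0)=1-mp$. All these masses are at least $\gamma$, so Proposition 7 applies with $d=1$. A sample from $\nu^n$ is a tuple $X=(X_1,\dots,X_m)$ of disjoint sets.

As in [FR], let $f_j(x)$ be the fraction of $k$-subsets of $x$ that lie in $\mathcal F_j$, with $f_j(x)=0$ if $|x|<k$. By symmetry, $\mathbb E_{\nu^n}\prod_jf_j\le\delta$.

Define a law $\Gamma$ on pairs $(X,S)$ as follows. Draw $X$ from $\nu^n$ conditioned on $k\le|X_j|\le k+2\tau n$ for all $j$. This event has probability at least $1/2$. Then choose independent uniform $k$-subsets $S_j\subseteq X_j$. By symmetry, $S=(S_1,\dots,S_m)$ has law $U$ and is independent of the sizes $|X_j|$.

Let $\Gamma'$ be $\Gamma$ conditioned on $S\in\prod_j\mathcal F_j$, and let $\pi$ be the law of $X$ under $\Gamma'$. Then $D(\pi\|\nu^n)\le\log(2/\delta)$.

Let $I_j$ be the relative entropy of the law of $(X_j,S_j)$ under $\Gamma'$ with respect to its law under $\Gamma$. We expand $I_j$ by the chain rule in both orders.

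*Revealing $X_j$ first.* Under $\Gamma'$, the set $S_j$ is uniform among the members of $\mathcal F_j$ inside $X_j$. Under $\Gamma$, the law of $X_j$ is pointwise at most $2\mu_p$. Hence
$$D(\pi_j\|\mu_p)+\mathbb E_{\pi_j}\log(1/f_j)\le I_j+\log2 .$$

*Revealing $S_j$ first.* Put $R=[n]\setminus\bigcup_iS_i$, so that $|R|\ge m\gamma n$. Under both laws, $X_j\setminus S_j$ is a uniform $\ell$-subset of $R$, where $\ell\le2\tau n$ is independent of $S$ and has the same distribution. Under $\Gamma$, given $S_j$, the set $R$ is a uniform $(n-mk)$-subset of $[n]\setminus S_j$. The conditional relative entropy of $R$ given $S_j$ is at most $D(\sigma\|U)=\log(1/\delta)$. So (9) gives
$$I_j\le D(\sigma_j\|\mathrm{unif})+\frac{2\tau}{m\gamma}\log\frac1\delta .$$

Substitute these bounds into Proposition 7. Since $2K\tau/\gamma=1/4$, we obtain
$$\frac14\log\frac1\delta\le K\sum_jD(\sigma_j\|\mathrm{unif})+Km+1 .$$
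For $\delta\le e^{-8(Km+1)}$, this is the hypothesis of Lemma 8 with $c=1/(16Km)$. ∎
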